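\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\length}{length}

\begin{document}

\title[Bi-Lipschitz parts and Assouad's theorem]{Quasisymmetric embeddings: a characterization of bi-Lipschitz parts and the sharp dimension in Assouad's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

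\begin{abstract}
Let $f$ be a quasisymmetric map from a subset of one Ahlfors $d$-regular metric space into another, where $d>1$. We show that, apart from a null set and a purely $1$-unrectifiable set, the domain splits into countably many pieces on which $f$ is bi-Lipschitz, and that purely $1$-unrectifiable sets are true exceptions. We also characterize, by a Carleson packing condition, the spaces on which all such maps have big bi-Lipschitz parts, or equivalently satisfy Gehring's $A_\infty$ theorem. In particular, uniform rectifiability is a quasisymmetric invariant of $d$-regular spaces for $d\geq2$.

For maps that raise dimension, we find the optimal target in Assouad's embedding theorem. If $\alpha\leq\frac12$, the $\alpha$-snowflake of a metric space $X$ admits a bi-Lipschitz embedding into $\bR^D$ if and only if $X$ has Assouad dimension less than $\alpha D$. The same holds for all $\alpha<1$ when $D$ exceeds twice the Nagata dimension of $X$.
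\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

An injective map $f$ between metric spaces is {\it $\eta$-quasisymmetric}, where $\eta$ is a homeomorphism of $[0,\infty)$, if
\[|x-y|\leq t|x-z|\quad\Longrightarrow\quad|f(x)-f(y)|\leq\eta(t)|f(x)-f(z)|.\]
Azzam \cite{Az} asked what guarantees that such a map is bi-Lipschitz on part of its domain. There are two classical kinds of maps with no such parts: the snowflake embeddings of Assouad \cite{As}, which raise dimension, and the singular maps of Beurling and Ahlfors \cite{BA}, which preserve it. In this paper we determine which Ahlfors regular spaces of dimension greater than one carry maps of the second kind, and how large a Euclidean space is needed for maps of the first kind.

We start with maps that preserve dimension. A complete metric space $X$ with more than one point is {\it $d$-regular} if its balls of radius $r\leq\diam X$ have Hausdorff measure $\cH^d$ comparable to $r^d$. The number $d$ need not be an integer.

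Gehring \cite{Ge} proved that a quasisymmetric self-map of $\bR^d$, $d\geq2$, pulls Lebesgue measure back to an $A_\infty$-weight. Heinonen and Koskela \cite{HK} extended this to homeomorphisms of $d$-regular spaces when the domain supports a $p$-Poincar\'e inequality with $p<d$, and \cite{KZ} allows $p=d$. Tyson \cite{Ty} showed that the $d$-modulus of curve families is quasi-invariant without any such inequality. These results get their force from rectifiable curves in the domain. For subsets of $\bR^d$, which may contain no curves at all, Semmes proved the following theorem in answer to a question of Heinonen. The quantitative form is due to Azzam.

\begin{theorem}[\cite{Se,Az}]\label{t:semmes}
Let $d\geq2$, let $E\subseteq\bR^d$ have positive measure, and let $f:E\to\bR^d$ be $\eta$-quasisymmetric. Then $f(E)$ has positive measure. If $E$ lies in a cube and fills a fraction $\delta$ of it, then a multiple of $f$ is $L(\eta,d,\delta,\tau)$-bi-Lipschitz on all but a fraction $\tau$ of $E$.
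\end{theorem}

This is the basis of Azzam's classification of the quasisymmetric maps $\bR^d\to\bR^D$ with big bi-Lipschitz parts; see also \cite{ABT}. The proof extends $f$ to a thicker set, and so uses that the target is $\bR^d$. Some control of the target is necessary, by examples of Romney \cite{Ro} and Ntalampekos and Romney \cite{NR}; see \cite{DPT} for the history of these questions. Our first result shows that regularity of the target suffices, and identifies the only possible obstruction in the domain. A set is {\it purely $1$-unrectifiable} if it meets every Lipschitz image of a subset of $\bR$ in an $\cH^1$-null set.

\begin{theorem}\label{t:qual}
Let $X$ be $d$-regular with $d>1$, and let $E\subseteq X$ be a Borel set.
\begin{enumerate}[\rm(a)]
\item If $f$ is a quasisymmetric map of $E$ into a $d$-regular space, then $E$ is the union of an $\cH^d$-null set, a purely $1$-unrectifiable Borel set, and countably many Borel sets on which $f$ is bi-Lipschitz.
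\item If $E$ is purely $1$-unrectifiable and $\cH^d(E)>0$, there is a quasisymmetric homeomorphism $f$ of $X$ onto a $d$-regular space such that $\lim_{y\to x}|f(x)-f(y)|/|x-y|=0$ for all $x$ in a subset of $E$ of positive measure.
\end{enumerate}
Thus all quasisymmetric maps of $E$ into $d$-regular spaces are bi-Lipschitz on countably many pieces covering almost all of $E$ if and only if $E$ has no purely $1$-unrectifiable Borel subset of positive measure.
\end{theorem}

The last condition holds whenever $\cH^d|_E$ has an Alberti representation, and hence in Lipschitz differentiability spaces \cite{Ba15}.

To state the quantitative version, embed $X$ isometrically in $\ell^\infty$ and fix a system $\Delta$ of dyadic cubes on $X$ (see Section \ref{s:prelims}). For a cube $Q$ with center $x_Q$ and side length $\ell(Q)$, let $B_Q$ be the closed ball of $\ell^\infty$ with center $x_Q$ and radius $2\ell(Q)$. We write $\cH^1_\infty$ for Hausdorff content.

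\begin{definition}
A family $\cG\subseteq\Delta$ is {\it $\ve$-thin} if, for every $Q\in\cG$ and every curve $\gamma$ in $\ell^\infty$ of length at most $\ell(Q)$,
\[\cH^1_\infty\Big(\gamma\cap\bigcup\{B_R: R\in\cG \text{ is a proper descendant of }Q\}\Big)\leq\ve\ell(Q).\]
It is {\it $C$-Carleson} if $\sum_{R\in\cG,\,R\subseteq Q}\cH^d(R)\leq C\cH^d(Q)$ for all $Q\in\Delta$.
\end{definition}

\begin{theorem}\label{t:main}
Let $X$ be $d$-regular with $d>1$. Below, $Y$ is an arbitrary $d$-regular space, $B$ is an arbitrary ball of $X$ with radius $r\leq\diam X$, and $c,L>0$ may depend on $X$, $\eta$, and the regularity constant of $Y$. The following are equivalent.
\begin{enumerate}
\item There are $\ve,C>0$ such that every $\ve$-thin family is $C$-Carleson.
\item For each $\tau>0$ there is $L$ such that, if $E\subseteq B$ is Borel and $f:E\to Y$ is $\eta$-quasisymmetric, there is $E'\subseteq E$ with $\cH^d(E\setminus E')\leq\tau\cH^d(B)$ and
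\begin{equation}\label{e:bilip}
\frac{|x-y|}{Lr}\leq\frac{|f(x)-f(y)|}{\diam f(E)}\leq\frac{L|x-y|}{r}\quad\text{for all distinct }x,y\in E'.
\end{equation}
\item There are $c,L$ such that every $\eta$-quasisymmetric homeomorphism $f:X\to Y$ satisfies \eqref{e:bilip} with $E=B$ and some $E'\subseteq B$ with $\cH^d(E')\geq c\cH^d(B)$.
\item There is $c$ such that every $\eta$-quasisymmetric homeomorphism $f:X\to Y$ satisfies the $A_\infty$ condition: for Borel sets $F\subseteq B$,
\[\cH^d(F)\geq(1-c)\cH^d(B)\quad\Longrightarrow\quad\cH^d(f(F))\geq c\cH^d(f(B)).\]
\end{enumerate}
\end{theorem}

Both theorems fail for $X=\bR$, by \cite{BA}.

For an integer $d$, a $d$-regular space is {\it uniformly rectifiable} if there are $c,L>0$ such that each ball of radius $r\leq\diam X$ contains an $L$-bi-Lipschitz image of a subset of $\bR^d$ with measure at least $cr^d$. For Euclidean sets this is the notion of David and Semmes \cite{DS93}.

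\begin{corollary}\label{c:UR}
Let $d\geq2$ be an integer. If two $d$-regular spaces are quasisymmetrically homeomorphic and one is uniformly rectifiable, then so is the other, quantitatively.
\end{corollary}

\begin{corollary}\label{c:PI}
Conditions {\rm(1)--(4)} hold if $X$ is $d$-regular, $d>1$, and supports a $p$-Poincar\'e inequality for some $p<\infty$. In particular, Theorem \ref{t:semmes} holds in every Carnot group of Hausdorff dimension $d>1$, with any $d$-regular space as target.
\end{corollary}

We turn to maps that raise dimension, and let $X$ be any metric space. For $0<\alpha<1$, the {\it snowflake} $X^\alpha$ is $X$ with the metric $|x-y|^\alpha$. The {\it Assouad dimension} $\dim_AX$ is the infimum of the $s$ for which there is $C$ such that
\begin{equation}\label{e:assouad}
\text{an $r$-separated subset of a ball of radius $t\geq r$ has at most $C(t/r)^s$ points.}
\end{equation}
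Assouad \cite{As} proved that if $\dim_AX<\infty$, then $X^\alpha$ has a bi-Lipschitz embedding into some $\bR^D$. Viewed as a map on $X$, this is quasisymmetric and has no bi-Lipschitz parts.

As Azzam notes when recalling this example, $D$ can be much larger than the dimension of $X$. Naor and Neiman \cite{NN} showed that for $\alpha\geq\frac12$ a constant multiple of the logarithm of the doubling constant suffices; see also \cite{ABN,DSn}. The least $D$ has been found for special spaces: the interval \cite{As}, ultrametric spaces \cite{LM}, and $\bR^d$ with $\alpha$ near $1$ \cite{DT}. Sharp results for general spaces concern embeddings into products of trees \cite{LS} and non-injective maps into $\bR^D$ \cite{Da}. Both involve the {\it Nagata dimension} $\dim_NX$. This is the least $k$ for which there is $c>0$ such that, for every $r>0$,
\begin{equation}\label{e:nagata}
\begin{gathered}
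\text{$X$ has a cover by sets of diameter at most $r$ such that}\\
\text{each set of diameter at most $cr$ meets at most $k+1$ of them.}
\end{gathered}
\end{equation}
Le Donne and Rajala \cite{LR} proved that $\dim_NX\leq\dim_AX$.

\begin{theorem}\label{t:assouad}
Let $X$ be a metric space, $0<\alpha<1$, and $D\geq1$ an integer. Suppose that either $\alpha\leq\frac12$ or $D\geq2\dim_NX+1$. Then $X^\alpha$ admits a bi-Lipschitz embedding into $\bR^D$ if and only if
\[\dim_AX<\alpha D.\]
\end{theorem}

Neither $\frac12$ nor $2\dim_NX+1$ can be improved: the $k$-skeleton of a $(2k+2)$-simplex has both dimensions equal to $k$, and by the van Kampen--Flores theorem it has no topological embedding into $\bR^{2k}$. We do not treat the range $D\leq2\dim_NX$, where such obstructions occur. We also make no attempt to optimize the distortion, which is much larger than in \cite{NN} as $\alpha\to1$.

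For example, the Heisenberg group has Assouad dimension $4$ and Nagata dimension $3$ \cite{LR}, so its snowflakes embed into $\bR^7$ exactly for $\frac47<\alpha<1$. To state a general consequence, let $\operatorname{Cdim}X$ be the infimum of the Assouad dimensions of all quasisymmetric images of $X$.

\begin{corollary}\label{c:cdim}
If $D\geq2\dim_NX+1$, then $X$ embeds quasisymmetrically into $\bR^D$ if and only if $\operatorname{Cdim}X<D$. If $G$ is a non-elementary hyperbolic group whose boundary has topological dimension $k$, and $D\geq2k+1$, then $G$ embeds quasi-isometrically into real hyperbolic $(D+1)$-space if and only if $\operatorname{Cdim}\partial G<D$.
\end{corollary}

\subsection{Outline of proof}

The implications of Theorem \ref{t:main} are proved as follows.
\begin{description}
\item[$(1)\Rightarrow(2)$] See Section \ref{s:1>2}, which also contains Theorem \ref{t:qual}(a). After the stretch factor of $f$ has dropped to some level, it can rebound by a factor $K$ only on a fraction $K^{-d}$ of the measure. If it drops again without rebounding, every curve loses a fraction $K^{-1}$ of its length. Since $d>1$, the curves are used up first.
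\item[$(2)\Rightarrow(3)$] Take $E=B$ and $\tau=\frac12$.
\item[$(3)\Rightarrow(4)$] If $F$ contains half of $E'$, then $\cH^d(f(F))\gtrsim(\diam f(B))^d\gtrsim\cH^d(f(B))$.
\item[$(4)\Rightarrow(1)$] See Section \ref{s:4>1}, which also contains Theorem \ref{t:qual}(b). We deform the metric by a Riesz product carried by a thin family.
\end{description}
Corollaries \ref{c:UR} and \ref{c:PI} are proved in Section \ref{s:examples}. Section \ref{s:assouad}, which can be read on its own, proves Theorem \ref{t:assouad} and Corollary \ref{c:cdim}.

\section{Preliminaries}\label{s:prelims}

\subsection{Notation}

We write $a\lesssim b$ for $a\leq Cb$, and $a\sim b$ for $a\lesssim b\lesssim a$; subscripts show additional dependences of $C$. Until Section \ref{s:assouad}, $X\subseteq\ell^\infty$ is $d$-regular with $d>1$, $\mu=\cH^d|_X$, and all constants may depend on $X$. The balls $B(x,r)$ are closed balls of $\ell^\infty$, and $tB(x,r)=B(x,tr)$. Lipschitz maps into $\ell^\infty$ extend to any larger domain with the same constant.

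A {\it curve} is a rectifiable path in $\ell^\infty$, parametrized by arc length. The content $\cH^1_\infty(A)$ is the infimum of $\sum\diam A_i$ over countable covers of $A$. It has the same null sets as $\cH^1$, and the content of a curve is at least the distance between its endpoints. Suppose that a Borel set $U$ satisfies $\cH^1_\infty(\gamma\cap U)\leq\ve\ell$ for all curves of length at most $\ell$. Cutting an arbitrary curve $\gamma$ from $u$ to $v$ into such pieces gives
\begin{equation}\label{e:cut}
\cH^1_\infty(\gamma\cap U)\leq\ve(\length\gamma+\ell),\qquad
|u-v|\leq\int_\gamma\one_{U^c}+\ve(\length\gamma+\ell).
\end{equation}

\subsection{Dyadic cubes}

By \cite{Ch,HyK}, there are $b,c_0\in(0,\frac12)$ and successively finer Borel partitions $\Delta_k$ of $X$ with the following property. Each $Q\in\Delta_k$ has a side length $\ell(Q)$, equal to a fixed multiple of $b^k$, and a center $x_Q\in Q$ with
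\begin{equation}\label{e:cube}
X\cap B(x_Q,c_0\ell(Q))\subseteq Q\subseteq B(x_Q,\ell(Q)).
\end{equation}
Let $\Delta$ consist of the cubes with $\ell(Q)\leq\diam X$, so that $\mu(Q)\sim\ell(Q)^d$. Cubes of different generations count as different even if they agree as sets, and $R\subseteq Q$ means that $R$ is $Q$ or one of its descendants. In that case $B_R\subseteq B_Q$ and $2B_R\subseteq2B_Q$. By \eqref{e:cube}, a fixed fraction of every cube lies in a descendant far from its complement. Iterating this gives $\sigma>0$ with
\begin{equation}\label{e:boundary}
\mu(\{x\in Q:\dist(x,X\setminus Q)\leq t\ell(Q)\})\lesssim t^\sigma\mu(Q).
\end{equation}

\subsection{Basic facts about quasisymmetric maps}

\begin{lemma}[{\cite[Proposition 10.8]{He}}]\label{l:diam}
If $f$ is $\eta$-quasisymmetric on a bounded set $A'$, and $A\subseteq A'$ satisfies $\diam A'\leq M\diam A$, then $\diam f(A')\sim_{\eta,M}\diam f(A)$.
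\end{lemma}

\begin{lemma}[{\cite[Chapter 16]{DS97}, \cite[Chapter 14]{He}}]\label{l:mdm}
Let $\nu$ be a doubling measure on $X$, and let $\delta$ be a metric with $\delta(x,y)^d\sim\nu(B(x,|x-y|))$. Then the identity $X\to(X,\delta)$ is quasisymmetric, and $(X,\delta)$ is $d$-regular with Hausdorff measure comparable to $\nu$, quantitatively.
\end{lemma}

\section{The Carleson condition implies bi-Lipschitz parts}\label{s:1>2}

The results of this section come from the following decomposition, which holds in every $d$-regular space with $d>1$.

\begin{theorem}\label{t:decomp}
Let $B$ be a ball of $X$ with radius $r\leq\diam X$, let $E\subseteq B$ be Borel, and let $f:E\to Y$ be $\eta$-quasisymmetric, where $Y$ is $d$-regular. Let $\ve,\tau>0$ and $N\geq1$. There is an $\ve$-thin family $\cG_0\cup\dots\cup\cG_N$ such that each $\cG_i$ is disjoint, each cube of $\cG_{i+1}$ is a proper descendant of one of $\cG_i$, and $\cG_0$ consists of $O(1)$ cubes of side $\sim r$. Moreover, there is a Borel partition $E=E_0\cup E'\cup E''$ such that
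\[\mu(E_0)\lesssim\tau\mu(B),\qquad\text{\eqref{e:bilip} holds on }E',\qquad E''\subseteq\bigcup\cG_N.\]
The implied constants depend only on $X$. The constant $L$ depends also on $\eta,\ve,\tau,N$, and the regularity constant of $Y$.
\end{theorem}

We first draw the two conclusions we need.

\begin{proof}[Proof of $(1)\Rightarrow(2)$]
Take $\ve$ and $C$ from (1). Then $N\mu(E'')\leq C\mu(\bigcup\cG_0)\lesssim C\mu(B)$, so it suffices to take $N\geq C/\tau$ and adjust $\tau$ by a constant factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:qual}(a)]
We may assume $E$ lies in a ball. Apply Theorem \ref{t:decomp} with $N=1$ and $\ve=\tau=2^{-m}$ to get sets $E_{0,m}$, $E'_m$, $E''_m$. Almost every point lies in only finitely many $E_{0,m}$. Such a point of $E$ belongs to some $E'_m$, or to $Z_n=\bigcap_{m\geq n}E''_m$ for some $n$. By \eqref{e:cut}, every curve $\gamma$ satisfies $\cH^1_\infty(\gamma\cap Z_n)\lesssim2^{-m}(\length\gamma+r)$ for all $m\geq n$. Hence $\bigcup Z_n$ is purely $1$-unrectifiable.
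\end{proof}

\subsection{Stopping-time cubes}

We now prove Theorem \ref{t:decomp}. Let $\ell_0$ be the largest side length not exceeding $r$; we consider only cubes of side at most $\ell_0$. Let $\cT$ be the family of cubes $Q$ such that $\mu(E\cap R)\geq\tau\mu(R)$ for all such cubes $R\supseteq Q$. Summing over the maximal cubes outside $\cT$ that meet $B$, we see that they cover a part of $E$ of measure $\lesssim\tau\mu(B)$. We put this part in $E_0$ and assume $\cT\neq\emptyset$.

For the rest of the section, implied constants may depend on $\eta$, $\tau$, and the regularity constant of $Y$. Rescale $Y$ so that $\diam f(E)=r$, and set
\[a(Q)=\frac{\diam f(E\cap Q)}{\ell(Q)},\qquad Q\in\cT.\]
Since $\diam(E\cap Q)\gtrsim\ell(Q)$, Lemma \ref{l:diam} shows that for $x,y\in E\cap MB_Q$,
\begin{equation}\label{e:a}
\begin{aligned}
|f(x)-f(y)|&\lesssim_Ma(Q)\ell(Q),\\
|f(x)-f(y)|&\gtrsim_Ma(Q)\ell(Q)\quad\text{if also }|x-y|\geq\ell(Q)/M.
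\end{aligned}
\end{equation}
It also shows that for $Q,R\in\cT$,
\begin{equation}\label{e:neighbor}
a(Q)\sim_Ma(R)\quad\text{if }2B_Q\cap2B_R\neq\emptyset\text{ and }M^{-1}\leq\ell(Q)/\ell(R)\leq M,
\end{equation}
and that $a(Q)\sim1$ if $\ell(Q)=\ell_0$. Let $C_1$ serve as the constant both in this last comparison and in \eqref{e:neighbor} with $M=1/b$.

The regularity of $Y$ is used only in the next lemma.

\begin{lemma}\label{l:weak}
For $Q\in\cT$ and $t>0$, the cubes $R\in\cT$ with $R\subseteq Q$ and $a(R)>t$ cover a set of measure $\lesssim(a(Q)/t)^d\mu(Q)$.
\end{lemma}

\begin{proof}
By the $5r$-covering lemma, choose such cubes $R_i$ so that the balls $B_{R_i}$ are disjoint and the balls $5B_{R_i}$ cover the set. Pick $z_i\in E\cap R_i$. Then $|z_i-z_j|\geq\ell(R_i)+\ell(R_j)$ for $i\neq j$. By quasisymmetry, for a small $c>0$ the balls of $Y$ with centers $f(z_i)$ and radii $ca(R_i)\ell(R_i)$ are disjoint. They lie in a ball of radius $2a(Q)\ell(Q)$. Therefore
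\[t^d\sum\ell(R_i)^d\leq\sum(a(R_i)\ell(R_i))^d\lesssim a(Q)^d\ell(Q)^d.\qedhere\]
\end{proof}

Let $K\geq C_1$ be large, and put $n=\lceil K^{(1+d)/2}\rceil$ and $J=nN$. As $d>1$,
\begin{equation}\label{e:d>1}
K/n\to0\quad\text{and}\quad nK^{-d}\to0\qquad\text{as }K\to\infty.
\end{equation}
We assume $n\geq100$. The parameter $\lambda\in(0,1/C_1)$ will be small depending on $K$.

Say that $R\in\cT$ {\it rebounds} if there are $0\leq j\leq J$ and $S\in\cT$ with
\[R\subseteq S,\qquad a(S)\leq C_1\lambda^j,\qquad a(R)>K\lambda^j.\]
For each $j$, apply Lemma \ref{l:weak} to the maximal cubes $S$ with $a(S)\leq C_1\lambda^j$. It follows that the rebounding cubes cover a set of measure $\lesssim JK^{-d}\mu(B)$. By \eqref{e:d>1} this is at most $\tau\mu(B)$ for large $K$, and we add its intersection with $E$ to $E_0$.

Let $\cT'$ be the family of cubes of $\cT$ not contained in a rebounding cube. Let $\cS_0$ consist of its cubes of side $\ell_0$. For $1\leq j\leq J$, let $\cS_j$ consist of the maximal cubes of $\cT'$ with $a\leq\lambda^j$. Each cube of $\cS_{j+1}$ lies in one of $\cS_j$. By maximality and the choice of $C_1$,
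\begin{equation}\label{e:lower}
a(S)\geq\lambda^j/C_1\quad\text{whenever }S\supseteq R\in\cS_j.
\end{equation}
If $\lambda$ is small enough, then
\begin{equation}\label{e:size}
\ell(R')\leq\ell(R)/n\quad\text{whenever }R\in\cS_j,\ R'\in\cS_{j+1},\ 2B_R\cap2B_{R'}\neq\emptyset.
\end{equation}
Otherwise, let $S\supseteq R$ be the smallest cube with $\ell(S)\geq\ell(R')$. Then \eqref{e:neighbor} and \eqref{e:lower} give $\lambda^{j+1}\geq a(R')\gtrsim_na(S)\gtrsim\lambda^j$, which is false for small $\lambda$.

\begin{lemma}\label{l:thin}
Suppose $\lambda$ is small enough. If $Q\in\cS_i$, $i+n\leq J$, and $\gamma$ is a curve of length at most $\ell(Q)$, then
\[\cH^1_\infty\Big(\gamma\cap\bigcup\{B_R:R\in\cS_{i+n},\ R\subseteq Q\}\Big)\lesssim\frac Kn\,\ell(Q).\]
\end{lemma}

We defer the proof to the next subsection.

\begin{proof}[Proof of Theorem \ref{t:decomp}]
Put $\cG_i=\cS_{in}$. By Lemma \ref{l:thin} and \eqref{e:d>1}, the union of these families is $\ve$-thin if $K$ is large. Let $E''$ be the part of $E\setminus E_0$ covered by $\cS_J$, and let $E'$ be the rest of $E\setminus E_0$. Every cube $Q$ containing a point $x\in E'$ belongs to $\cT'$ and satisfies $\lambda^J<a(Q)\leq K$. Given another $y\in E'$, choose such a cube with $\ell(Q)\sim|x-y|$. Then \eqref{e:a} gives \eqref{e:bilip}.
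\end{proof}

\subsection{Crossing a stopping cube and the proof of Lemma \ref{l:thin}}

Let $V_j=\bigcup_{R\in\cS_j}2B_R$, so that $V_{j+1}\subseteq V_j$.

\begin{lemma}\label{l:cross}
Suppose $\lambda$ is small enough. Let $1\leq j<J$ and $R\in\cS_j$. If $\gamma$ is a curve in $2B_R$ of length at most $n\ell(R)$ whose endpoints are $2\ell(R)$ apart, then
\[\int_\gamma\one_{V_j\setminus V_{j+1}}\gtrsim\frac{\ell(R)}K.\]
\end{lemma}

\begin{proof}
Write $\ell=\ell(R)$, and suppose the integral is less than $\beta\ell$, where $\beta\leq\frac1{10}$. We must show $\beta\gtrsim1/K$. There is a finite union $W$ of balls $2B_{R'}$, $R'\in\cS_{j+1}$, outside which $\gamma$ spends time less than $\beta\ell$.

Let $t_1$ be the first time at which $\gamma$ is in $W$. Given $t_i$, choose one of these balls $2B_{R_i}$ containing $\gamma(t_i)$, and put $\ell_i=\ell(R_i)$. Let $t_{i+1}$ be the first time $t\geq t_i+\ell_i$ with $\gamma(t)\in W$, and put $g_i=t_{i+1}-t_i-\ell_i$. The process stops at some $t_m$. By \eqref{e:size},
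\[\ell_i\leq\ell/n,\qquad\sum\ell_i\leq(n+1)\ell,\qquad\sum g_i\leq\beta\ell.\]
Choose $z_i\in E\cap R_i$, so that $|z_i-\gamma(t_i)|\leq5\ell_i$. Then $|z_1-z_m|\geq2\ell-\beta\ell-11\ell/n\geq\ell$. By \eqref{e:a} and \eqref{e:lower},
\begin{equation}\label{e:ends}
|f(z_1)-f(z_m)|\gtrsim\lambda^j\ell.
\end{equation}

We claim that
\begin{equation}\label{e:step}
|f(z_i)-f(z_{i+1})|\lesssim\lambda^{j+1}(\ell_i+\ell_{i+1})+K\lambda^jg_i.
\end{equation}
Note that $|z_i-z_{i+1}|\leq6\ell_i+5\ell_{i+1}+g_i$. If $g_i\leq\max\{\ell_i,\ell_{i+1}\}$, apply \eqref{e:a} to the larger of $R_i$ and $R_{i+1}$. Otherwise there are cubes $R_i\subseteq S'\subseteq S$ with $\ell(S')\sim g_i$ and $\ell(S)=\ell$. The balls $2B_S$ and $2B_R$ both contain $\gamma(t_i)$, so $a(S)\leq C_1\lambda^j$. As $S'$ does not rebound, $a(S')\leq K\lambda^j$. Now \eqref{e:a} for $S'$ gives \eqref{e:step}.

Summing \eqref{e:step} and comparing with \eqref{e:ends}, we get $1\lesssim n\lambda+K\beta$. For small $\lambda$ this gives $\beta\gtrsim1/K$.
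\end{proof}

\begin{proof}[Proof of Lemma \ref{l:thin}]
Let $h$ be the content in question. We may assume $\diam\gamma>8\ell(Q)/n$. Fix $j$ with $i<j<i+n$, and consider the cubes $R\in\cS_j$ with $R\subseteq Q$ and $B_R\cap\gamma\neq\emptyset$. Their balls cover the set we are measuring. Select a subfamily for which the balls $2B_R$ are disjoint and the balls $10B_R$ still cover it. Then $h\lesssim\sum\ell(R)$, the sum being over the selected cubes.

Each of them has $\ell(R)\leq\ell(Q)/n$ by \eqref{e:size}. Follow $\gamma$ in a suitable direction from a point of $B_R$ until it is first at distance $2\ell(R)$ from that point. This gives disjoint subcurves $\gamma_R\subseteq2B_R$. The cubes with $\length\gamma_R>n\ell(R)$ contribute at most $\ell(Q)/n$ to the sum, and Lemma \ref{l:cross} applies to the others. Thus
\[h\lesssim\frac{\ell(Q)}n+K\int_\gamma\one_{V_j\setminus V_{j+1}}.\]
The sets $V_j\setminus V_{j+1}$ are disjoint, so summing over $j$ gives $(n-1)h\lesssim K\ell(Q)$.
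\end{proof}

\section{Thin families give singular maps}\label{s:4>1}

In this section we prove $(4)\Rightarrow(1)$ and Theorem \ref{t:qual}(b). We deform $X$ by a doubling measure, in the manner of David and Semmes \cite{DS97}. The principle that distances can be shrunk near a set that curves hardly meet is familiar from \cite{ACP,Ba20,AGPP}; for related deformations see \cite{KL}.

Let $\cG_1,\cG_2,\dots$ be finite, possibly empty, families of disjoint cubes, each cube of $\cG_{j+1}$ being a proper descendant of one of $\cG_j$. Call the cubes of $\cG_{j+1}$ inside $Q\in\cG_j$ its {\it successors}, and let $U(Q)$ be the union of their balls $B_R$. Put $G_j=\bigcup\cG_j$.

\begin{theorem}\label{t:deform}
There are $\kappa_0,\theta\in(0,1)$ depending only on $X$ with the following property. Let $\kappa_0\geq\kappa_1\geq\kappa_2\geq\dots>0$ and $\ve_j=\kappa_{j+1}/40$. Suppose that for every $Q\in\cG_j$,
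\begin{enumerate}[\rm(i)]
\item the successors of $Q$ are at distance at least $10\kappa_j\ell(Q)$ from $X\setminus Q$;
\item $\cH^1_\infty(\gamma\cap U(Q))\leq\ve_j\ell(Q)$ for all curves $\gamma$ of length at most $\ell(Q)$.
\end{enumerate}
Then there are a metric $\delta$ on $X$ and positive functions $w_0=1,w_1,w_2,\dots$, with $w_j=w_{j-1}$ off $G_j$ and $\int_{G_1}w_j\,d\mu=\mu(G_1)$, such that:
\begin{enumerate}[\rm(a)]
\item the identity $X\to(X,\delta)$ is quasisymmetric, and $(X,\delta)$ is $d$-regular with Hausdorff measure comparable to a weak limit $\nu$ of the $w_j\mu$, which is doubling on $X$;
\item $\int_{G_j}\sqrt{w_j}\,d\mu\leq\theta^j\mu(G_1)$;
\item $\delta(x,y)\sim w_j(x)^{1/d}|x-y|$, where $j\geq0$ is the number of cubes of $\bigcup_i\cG_i$ containing both of the distinct points $x$ and $y$.
\end{enumerate}
All constants, and the function $\eta$, depend only on $X$.
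\end{theorem}

\subsection{Reduction to Theorem \ref{t:deform}}

Testing (ii) on a segment issuing from $x_R$ shows that
\begin{equation}\label{e:small}
\ell(R)\leq\ve_j\ell(Q)\quad\text{for each successor $R$ of }Q\in\cG_j.
\end{equation}
So if (ii) holds, any successor that violates (i) lies within $11\kappa_j\ell(Q)$ of $X\setminus Q$. By \eqref{e:boundary}, discarding such successors loses measure $\lesssim\kappa_j^\sigma\mu(Q)$.

\begin{proof}[Proof of $(4)\Rightarrow(1)$]
Suppose (1) fails, and let $N$ be large. Take all $\kappa_j$, $j\geq1$, equal to a number $\kappa$ for which the loss just described is at most $N^{-2}\mu(Q)$. There is a $(\kappa/40)$-thin family that is not $N^2$-Carleson. It contains a cube $Q_0$ whose $N$th-generation descendants in the family cover more than $(1-1/N)\mu(Q_0)$. Indeed, otherwise its Carleson constant would be at most $N\sum_{i\geq0}(1-1/N)^i=N^2$.

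Start with $\cG_1=\{Q_0\}$ and take the next $N$ generations of the family. Discard the cubes violating (i), with their descendants, and pass to finite subfamilies. We obtain $\cG_1,\dots,\cG_{N+1}$ with $\mu(Q_0\setminus G_{N+1})\leq3\mu(Q_0)/N$. Let the later families be empty, and apply Theorem \ref{t:deform}. Here $\nu=w_{N+1}\mu$. By (b), the set $F=\{x\in G_{N+1}:w_{N+1}(x)\leq\theta^N\}$ satisfies
\[\mu(Q_0\setminus F)\leq(3/N+\theta^{N/2})\mu(Q_0),\qquad\nu(F)\leq\theta^N\mu(Q_0).\]
The ball $B=X\cap B(x_{Q_0},c_0\ell(Q_0))$ has $\nu(B)\sim\nu(Q_0)=\mu(Q_0)\sim\mu(B)$. The data in (a) do not depend on $N$. Hence, for large $N$, the set $F\cap B$ violates (4) for the identity $X\to(X,\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:qual}(b)]
Choose a compact $Z\subseteq E$ with $\mu(Z)>0$. We claim that for all $\ve,\ell>0$, some neighborhood $\{z\in\ell^\infty:\dist(z,Z)\leq1/m\}$ meets every curve of length at most $\ell$ in content at most $\ve\ell$.

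If not, let the $1$-Lipschitz maps $\gamma_m:[0,\ell]\to\ell^\infty$ be counterexamples. A subsequence of the compact sets
\[\{(t,z)\in[0,\ell]\times Z:|\gamma_m(t)-z|\leq1/m\}\]
converges in the Hausdorff metric. The limit is the graph of a $1$-Lipschitz map from a compact subset of $\bR$ into $Z$. The image of this map is compact and $\cH^1$-null, so it has an open neighborhood in $\ell^\infty$ of content less than $\ve\ell$. For large $m$ in the subsequence, this neighborhood contains every point of $\gamma_m$ within $1/m$ of $Z$. This contradiction proves the claim.

Let $\cG_1$ consist of the cubes of one generation that meet $Z$. Choose the $\kappa_j$ so that $\sum\kappa_j^\sigma\mu(G_1)$ is much smaller than $\mu(Z)$. Given $Q\in\cG_j$, take as successors its descendants of a very late generation that meet $Z$ and satisfy (i). By the claim, we can arrange (ii). Then $Z'=Z\cap\bigcap G_j$ has positive measure.

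By (b), $\sum_j\sqrt{w_j}$ is integrable on $Z'$, so $w_j\to0$ almost everywhere on $Z'$. By (i), each $x\in Z'$ is an interior point of a cube of every $\cG_j$. So the index $j$ in (c) tends to infinity as $y\to x$, and the identity $X\to(X,\delta)$ is the required map.
\end{proof}

\subsection{The Riesz product}

We now prove Theorem \ref{t:deform}. Fix an integer $p$ so large that every cube $Q$ has two disjoint descendants $Q^-,Q^+$ of side $b^p\ell(Q)$ inside $B(x_Q,c_0\ell(Q)/2)$. Label them so that $\mu(Q^-)\leq\mu(Q^+)$, and set
\[\phi_Q=1-\frac12\one_{Q^-}+\frac{\mu(Q^-)}{2\mu(Q^+)}\one_{Q^+},\qquad w_j=\prod_{i\leq j}\ \prod_{Q\in\cG_i}\phi_Q.\]
Take $\kappa_0=b^p$. By \eqref{e:small}, $w_{j-1}$ is constant on each cube of $\cG_j$. We have $\frac12\leq\phi_Q\leq\frac32$, and $\phi_Q$ has mean $1$ on $Q$. As it equals $\frac12$ on a fixed fraction of $Q$, the mean of $\sqrt{\phi_Q}$ on $Q$ is at most some $\theta<1$. This gives (b) by induction.

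Call $Q^\pm$ {\it marked} if $Q\in\bigcup_j\cG_j$, and give it as weight the value of $\phi_Q$ on it. For $A\subseteq X$ of positive diameter, let $w(A)$ be the product of the weights of the marked cubes containing $A$. Then
\begin{equation}\label{e:wA}
w(A)\sim_Mw(A')\quad\text{if }A\subseteq A'\subseteq X\text{ and }\diam A'\leq M\diam A.
\end{equation}
To see this, note that the marked cubes containing $A$ form a chain whose side lengths decrease geometrically and are at least $\frac12\diam A$. If $Q^\pm$ is in this chain and $c_0\ell(Q)\geq2\diam A'$, then $A'\subseteq Q$ by \eqref{e:cube}, and so $A'$ lies in all earlier members of the chain. Thus all but $O_M(1)$ members contain $A'$.

Let $S\in\Delta$. The factors $\phi_Q$ with $Q\subseteq S$ do not change the mass of $S$, and all but $O(1)$ of the other factors are constant on $S$. So $\int_Sw_j\,d\mu\sim w(S)\mu(S)$ for large $j$. Let $\nu$ be a weak limit of a subsequence of the $w_j\mu$. For $x\in X$ and $r\leq\diam X$, the ball $B(x,r/2)$ contains a cube of side $\sim r$, and $X\cap B(x,2r)$ is covered by $O(1)$ such cubes. With \eqref{e:wA} this gives
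\[\nu(B(x,r))\sim w(X\cap B(x,r))\,r^d.\]
Hence $\nu$ is doubling, and
\[q(x,y):=w(\{x,y\})^{1/d}|x-y|\sim\nu(B(x,|x-y|))^{1/d}.\]
Also, $q$ satisfies the comparison in (c). Let $\delta(x,y)$ be the infimum of $\sum q(x_i,x_{i+1})$ over finite chains in $X$ from $x$ to $y$. By Lemma \ref{l:mdm}, Theorem \ref{t:deform} follows from the next lemma.

\begin{lemma}\label{l:chain}
If $x=x_0,x_1,\dots,x_m=y$ are distinct points of $X$, then $q(x,y)\lesssim\sum q(x_i,x_{i+1})$.
\end{lemma}

\subsection{Weighted lengths and the proof of Lemma \ref{l:chain}}

Only finitely many families affect a given chain, so we may assume that $\cG_j=\emptyset$ for large $j$. Let $U_j=\bigcup_{Q\in\cG_j}B_Q$, and define on $\ell^\infty$
\[\rho_j(z)=2^{-\#\{i>j\,:\,z\in U_i\}}.\]
Then $\rho_j=1$ off $U_{j+1}$, and $\rho_{j+1}\leq2\rho_j$.

For $Q\in\cG_j$, let $N(Q)$ be the closed $\kappa_j\ell(Q)$-neighborhood of $U(Q)$ in $\ell^\infty$. By \eqref{e:small}, each of its points is within $2\kappa_j\ell(Q)$ of a successor of $Q$. Hence $N(Q)\subseteq B_Q$, and by (i) the sets $N(Q)$, $Q\in\cG_j$, are disjoint.

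\begin{lemma}\label{l:local}
If $Q\in\cG_j$ and $\gamma$ is a curve in $N(Q)$ from $u$ to $v$, then
\begin{equation}\label{e:local}
|u-v|\leq2\int_\gamma\rho_j+\ve_j\ell(Q).
\end{equation}
In particular, if $\gamma$ starts in $U(Q)$ and is stopped when it is first at distance $\kappa_j\ell(Q)$ from its starting point, then
\begin{equation}\label{e:exit}
\kappa_j\ell(Q)\leq4\int_\gamma\rho_j.
\end{equation}
\end{lemma}

\begin{proof}
We use downward induction on $j$, the statement being vacuous for large $j$. If $\gamma\subseteq B_R$ for a successor $R$ of $Q$, apply (ii) to the segment $[u,v]\subseteq U(Q)$. So assume this is not the case.

If $R$ is a successor and $\gamma$ meets $U(R)$, then $\gamma$ is not contained in $N(R)$. It therefore has a subcurve in $N(R)$ to which \eqref{e:exit} applies with $j+1$ in place of $j$. Summing over these $R$ gives
\[\sum\ell(R)\leq\frac4{\kappa_{j+1}}\int_\gamma\rho_{j+1}.\]
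Now follow $\gamma$ until it first meets some $U(R)$, go along a segment to the last point of $\gamma$ in $U(R)$, and continue in the same way. Call the new curve $\gamma'$. The inserted segments lie in the balls $B_R\subseteq U(Q)$, and $\rho_{j+1}=1$ almost everywhere on the retained parts. Thus
\[\length\gamma'\leq\int_\gamma\rho_{j+1}+4\sum\ell(R)\leq\frac{34}{\kappa_{j+1}}\int_\gamma\rho_j.\]
Since $\rho_j=1$ on $N(Q)\setminus U(Q)$, the part of $\gamma'$ outside $U(Q)$ has length at most $\int_\gamma\rho_j$. Applying \eqref{e:cut} to $\gamma'$, and using $34\ve_j\leq\kappa_{j+1}$, we get \eqref{e:local}. Finally, \eqref{e:exit} follows since $\ve_j\leq\kappa_j/2$.
\end{proof}

Let $\gamma$ be any curve from $u$ to $v$. Follow it until it meets some $U(Q)$ with $Q\in\cG_j$, then until it has moved a distance $\kappa_j\ell(Q)$, and repeat. On pieces of the first kind $\rho_j=1$ almost everywhere, and \eqref{e:exit} applies to completed pieces of the second kind. Only the last piece can be incomplete, so
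\begin{equation}\label{e:global}
|u-v|\leq4\int_\gamma\rho_j+\sum_{Q\in\cG_j}\kappa_j\ell(Q)\one_{N(Q)}(v).
\end{equation}

\begin{proof}[Proof of Lemma \ref{l:chain}]
Put $r=|x-y|$. If some step starts in $B(x,r)$ and has length at least $r$, it alone contributes $\gtrsim q(x,y)$, because $\nu$ is doubling. Otherwise, stop the chain at its first point $z$ with $|z-x|\geq r$. The stopped chain lies in $B(x,2r)$.

Let $j\geq1$ be the least index for which no $Q\in\cG_j$ satisfies both $x\in N(Q)$ and $\kappa_j\ell(Q)>r/2$. If $j\geq2$, there is such a cube $P\in\cG_{j-1}$, and (i) gives $X\cap B(x,2r)\subseteq P$. In that case let $\omega$ be the constant value of $w_{j-2}$ on $P$. If $j=1$, let $\omega=1$.

No cube of $\cG_{j+1}$ contains both $x$ and $y$. Otherwise the cube $Q\in\cG_j$ above it would satisfy $x\in N(Q)$ and $r\leq2\ve_j\ell(Q)$, contrary to the choice of $j$. Thus $q(x,y)\lesssim\omega^{1/d}r$.

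Now consider a step $u,v$ of the stopped chain. Suppose that for exactly $k$ indices $i>j$ a cube of $\cG_i$ contains both $u$ and $v$. Then $w(\{u,v\})\geq2^{-k-2}\omega$, while $\rho_j\leq2^{-k}$ on $[u,v]$ by convexity of balls. Hence $q(u,v)\gtrsim\omega^{1/d}\int_{[u,v]}\rho_j$. Let $\gamma$ be the polygon that follows the chain from $z$ back to $x$. By \eqref{e:global} and the choice of $j$, we have $r\leq4\int_\gamma\rho_j+r/2$. Therefore $\sum q(x_i,x_{i+1})\gtrsim\omega^{1/d}r\gtrsim q(x,y)$.
\end{proof}

\section{Big pieces or a Poincar\'e inequality imply the Carleson condition}\label{s:examples}

\begin{theorem}\label{t:examples}
If $X$ is uniformly rectifiable, or supports a $p$-Poincar\'e inequality with $p<\infty$, then condition {\rm(1)} of Theorem \ref{t:main} holds.
\end{theorem}

\begin{proof}
Let $Q$ belong to an $\ve$-thin family, and let $U$ be the union of its proper descendants in the family. It is enough to show that $\mu(Q\setminus U)\gtrsim\mu(Q)$ when $\ve$ is small, since the measures of successive generations then decay geometrically. Write $\ell=\ell(Q)$.

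Suppose $X$ is uniformly rectifiable. There are $A\subseteq\bR^d$ and an $L$-bi-Lipschitz map $g:A\to Q$ with $\mu(g(A))\gtrsim\ell^d$. Assume that $U$ contains half of $g(A)$. By Fubini's theorem, some segment of length $\lesssim\ell$ meets $g^{-1}(U)$ in a set of length $\gtrsim\ell$. A Lipschitz extension of $g$ maps this segment to a curve of length $\lesssim\ell$ that meets $U$ in content $\gtrsim\ell$. For small $\ve$, this contradicts \eqref{e:cut}.

Suppose instead that $X$ supports a $p$-Poincar\'e inequality, with dilation factor $\Lambda$. Then $X$ is quasiconvex \cite[Theorem 8.3.2]{HKST}. Put $g=\ve+\one_{X\setminus U}$, and let $u(x)$ be the infimum of $\int_\gamma g$ over curves in $X$ from $x_Q$ to $x$. Then $u$ is Lipschitz with upper gradient $g$, and by \eqref{e:cut},
\[|x-x_Q|-\ve\ell\leq u(x)\lesssim|x-x_Q|.\]
For small $\ve$, the mean oscillation of $u$ on $X\cap B(x_Q,c_0\ell/\Lambda)$ is therefore $\gtrsim\ell$. The Poincar\'e inequality gives $1\lesssim\ve+(\mu(Q\setminus U)/\mu(Q))^{1/p}$, as required.
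\end{proof}

Corollary \ref{c:PI} follows, since Carnot groups are regular and support a Poincar\'e inequality.

\begin{proof}[Proof of Corollary \ref{c:UR}]
Let $X$ be uniformly rectifiable, and let $f:X\to Y$ be a quasisymmetric homeomorphism onto a $d$-regular space. Consider a ball of $Y$ with radius $s\leq\diam Y$. By Lemma \ref{l:diam}, it contains $f(B)$ for some ball $B$ of $X$ with $\diam f(B)\gtrsim s$. Let $F\subseteq B$ be a bi-Lipschitz image of a subset of $\bR^d$ with $\mu(F)\geq c\mu(B)$. By Theorem \ref{t:examples}, we may apply condition (2) of Theorem \ref{t:main} with $E=B$ and $\tau=c/2$. Then $f(F\cap E')$ has measure $\gtrsim s^d$. After rescaling the parameter set, it is a bi-Lipschitz image of a subset of $\bR^d$ with a controlled constant.
\end{proof}

\section{Embedding snowflakes in the least dimension}\label{s:assouad}

From now on, $X$ is a general metric space. The main part of Theorem \ref{t:assouad} is the following.

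\begin{theorem}\label{t:embed}
Suppose $X$ satisfies \eqref{e:assouad} and \eqref{e:nagata}, $0<\alpha<1$, $s<\alpha D$, and $2k<D$. Then $X^\alpha$ has a bi-Lipschitz embedding into $\bR^D$. The distortion depends only on $\alpha,s,D$, and the constants in \eqref{e:assouad} and \eqref{e:nagata}.
\end{theorem}

\subsection{Reduction to one scale}

Implied constants in this section depend only on the quantities just listed. Fix $\theta\in(0,1)$ with $s<\theta\alpha D$.

\begin{lemma}\label{l:step}
Suppose in addition that $X$ is finite. There is $C_2\lesssim1$ such that the following holds for all $R\geq4$. If $F:X\to\bR^D$ satisfies $|F(x)-F(y)|\leq|x-y|$ whenever $|x-y|\leq R$, then there is $F':X\to\bR^D$ with
\begin{enumerate}[\rm(a)]
\item $|F'-F|\leq C_2R^{\theta\alpha}$;
\item $|F'(x)-F'(y)|\leq C_2|x-y|$ whenever $|x-y|\leq1$;
\item $|F'(x)-F'(y)|\geq(C_2\log R)^{-1}$ whenever $1\leq|x-y|\leq R$.
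\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:embed}]
The hypotheses pass to subsets and rescalings, and $X$ is separable. By a diagonal argument we may assume $X$ is finite. Choose $R$ so large that
\[R^\alpha\geq2,\qquad C_2R^{\alpha-1}\leq1,\qquad2C_2R^{-(1-\theta)\alpha}\leq(4C_2\log R)^{-1}\leq\tfrac12.\]
Put $r_j=R^{-j}\diam X$ and $F_0=0$. Given $F_{j-1}$, apply Lemma \ref{l:step} to the metric $|x-y|/r_j$ and the map $r_j^{-\alpha}F_{j-1}$, and set $F_j=r_j^\alpha F'$. The hypothesis of the lemma holds by (b) at the previous step, since $C_2R^{\alpha-1}\leq1$.

Let $f=F_J$, where $r_J$ is less than every positive distance in $X$. By (a),
\[|f-F_j|\leq\sum_{i>j}C_2R^{\theta\alpha}r_i^\alpha\leq\frac{r_j^\alpha}{4C_2\log R}.\]
Suppose $r_j<|x-y|\leq r_{j-1}$. Using (c) for $F_j$ and (b) for $F_{j-1}$, we find
\[\frac{r_j^\alpha}{2C_2\log R}\leq|f(x)-f(y)|\leq(C_2+1)r_{j-1}^\alpha.\]
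Both sides are comparable to $|x-y|^\alpha$.
\end{proof}

We prove Lemma \ref{l:step} in the next two subsections. The map $F'$ factors through the $k$-dimensional nerve of a cover. We place the vertices at random so that few of them crowd together, and then perturb them into general position. This two-stage plan resembles the thick embeddings of Gromov and Guth \cite{GG}. Random embeddings of doubling spaces and the local lemma were used in \cite{ABN,NN}, and nerves in \cite{LS,Da}. The moment estimate below imitates those for local times \cite{Be}.

We use the Lov\'asz local lemma \cite{AS} in the following form. Suppose finitely many events are determined by independent variables, each has probability at most $p$, and each shares variables with at most $m$ others. If $ep(m+1)\leq1$, then with positive probability none of them occurs.

\subsection{Spreading the vertices}

Take the cover from \eqref{e:nagata} with $r=\frac12$. We may assume $c\leq\frac12$; put $h=c/8$. Divide a maximal $h$-separated subset of $X$ into nonempty sets $A_i$ lying in distinct members of the cover. Pick $z_i\in A_i$, and define
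\[\psi_i=(2h-\dist(\cdot,A_i))_+,\qquad\varphi_i=\psi_i\Big/\sum_l\psi_l.\]
Then $\sum\psi_l\geq h$, and at most $k+1$ of the $\varphi_i$ are nonzero at each point. The $\varphi_i$ are $O(1)$-Lipschitz. The set $\{\varphi_i>0\}$ contains $z_i$ and has diameter less than $1$. The points $z_i$ are $h$-separated.

For each integer $m$ with $h/6\leq2^m\leq R^\theta$, let $X_m$ be a maximal $2^m$-separated subset of $X$. Let $\xi_{m,v}$, $v\in X_m$, be independent and uniformly distributed in the unit ball of $\bR^D$. With $\chi(t)=\min\{1,(2-t)_+\}$, put
\[P(x)=F(x)+\sum_m2^{m\alpha}\sum_{v\in X_m}\chi(2^{-m}|x-v|)\,\xi_{m,v},\qquad p_i=P(z_i).\]
At each point, the inner sum has $O(1)$ nonzero terms. Summing the geometric series $\sum2^{m\alpha}$ and $\sum2^{m(\alpha-1)}$, we get, for every outcome,
\begin{equation}\label{e:P}
|P-F|\lesssim R^{\theta\alpha},\qquad|P(x)-P(y)|\lesssim|x-y|\quad\text{if }|x-y|\leq R.
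\end{equation}

\begin{lemma}\label{l:spread}
For every $M\geq1$ there is an outcome such that, for all $i$,
\[n_i:=\#\{l\neq i:|z_l-z_i|\leq2R,\ |p_l-p_i|\leq M\}\lesssim_M\log R.\]
\end{lemma}

\begin{proof}
Let $y_0=z_i,y_1,\dots,y_n$ be distinct points among the $z_l$, all within $2R$ of $z_i$. Put $t_l=\dist(y_l,\{y_0,\dots,y_{l-1}\})$, so $t_l\geq h$. Choose the largest available $m$ with $2^m\leq t_n/3$, and a point $v\in X_m$ within $2^m$ of $y_n$. Then $2^m\sim\min\{t_n,R^\theta\}$.

The variable $\xi_{m,v}$ has coefficient $2^{m\alpha}$ in $P(y_n)$ and does not occur in $P(y_0),\dots,P(y_{n-1})$. Given all other variables, the probability that $|P(y_n)-P(y_0)|\leq M$ is thus at most $(M2^{-m\alpha})^D$. By induction on $n$,
\begin{equation}\label{e:moment}
\mathbb P\big(|P(y_l)-P(y_0)|\leq M\text{ for }1\leq l\leq n\big)\leq\prod_{l=1}^nC\min\{t_l,R^\theta\}^{-\alpha D},
\end{equation}
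where $C\lesssim_M1$. For fixed $y_0,\dots,y_{l-1}$, condition \eqref{e:assouad} and $s<\theta\alpha D$ give
\[\sum_{y_l}\min\{t_l,R^\theta\}^{-\alpha D}\leq\sum_{y_l}\Big(R^{-\theta\alpha D}+\sum_{l'<l}|y_l-y_{l'}|^{-\alpha D}\Big)\lesssim R^{s-\theta\alpha D}+l\lesssim l.\]
Summing \eqref{e:moment} over $y_n,\dots,y_1$ in turn, we obtain $\mathbb E\binom{n_i}n\leq C_3^n$ with $C_3\lesssim_M1$. By the binomial theorem,
\[\mathbb E\Big(1+\frac1{2C_3}\Big)^{n_i}\leq2.\]
Hence $\mathbb P(n_i>t)\leq2e^{-c_1t}$, where $c_1\gtrsim_M1$.

The number $n_i$ depends only on the $\xi_{m,v}$ with $|v-z_i|\leq4R$. So each event $\{n_i>t\}$ shares variables with $O(R^s)$ others. The local lemma applies when $t$ is a large multiple of $\log R$.
\end{proof}

\subsection{General position and the proof of Lemma \ref{l:step}}

\begin{proof}[Proof of Lemma \ref{l:step}]
Call the sets $\Sigma(x)=\{i:\varphi_i(x)>0\}$ {\it simplices}. Each has at most $k+1$ elements, and each index belongs to $O(1)$ simplices. By \eqref{e:P}, the sets $\{p_i:i\in\Sigma(x)\}$ have diameter at most some $C_4\lesssim1$ for every outcome. Fix the outcome given by Lemma \ref{l:spread} with $M=2C_4+3$.

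Let $\zeta_i$ be independent and uniformly distributed in the unit ball of $\bR^D$, and set
\[p_i'=p_i+\zeta_i,\qquad F'(x)=\sum_i\varphi_i(x)p_i'.\]
Then $|F'-P|\lesssim1$, so (a) follows from \eqref{e:P}. Property (b) follows from \eqref{e:P} and the identity
\[F'(x)-F'(y)=\sum_i(\varphi_i(x)-\varphi_i(y))(p_i'-P(x)).\]

For (c), consider the pairs $\Sigma=\Sigma(x)$, $\Sigma'=\Sigma(y)$ with $1\leq|x-y|\leq R$. The two simplices in such a pair are disjoint. For $0<\beta<1$, call the pair {\it bad} if the convex hulls of $\{p_i'\}_{i\in\Sigma}$ and $\{p_l'\}_{l\in\Sigma'}$ are at distance less than $\beta$.

A pair can be bad only if $|p_i-p_l|\leq M$ for all $i\in\Sigma$ and $l\in\Sigma'$. Also $|z_i-z_l|\leq R+2\leq2R$. By Lemma \ref{l:spread}, each index therefore occurs in $O(\log R)$ pairs that can be bad.

If a pair is bad, there are barycentric coordinates $(u_i)$ and $(v_l)$ with
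\[\Big|\sum_{i\in\Sigma}u_ip_i'-\sum_{l\in\Sigma'}v_lp_l'\Big|\lesssim\beta.\]
Since both hulls have diameter $O(1)$, we may take $(u,v)$ from a fixed $\beta$-net of the parameter space, which has $O(\beta^{-2k})$ points. For fixed $(u,v)$, some $u_i$ is at least $1/(k+1)$. Conditioning on all variables except $\zeta_i$, we see that the inequality has probability $O(\beta^D)$. Thus the pair is bad with probability
\[\lesssim\beta^{D-2k}\leq\beta.\]
By the local lemma, if $\beta$ is a small multiple of $1/\log R$, there is an outcome with no bad pairs. For this outcome, (c) holds.
\end{proof}

\subsection{The proofs of Theorem \ref{t:assouad} and Corollary \ref{c:cdim}}

We use Luukkainen's theorem \cite{Lu} that porous subsets of $\bR^D$ have Assouad dimension less than $D$. Thus, if $A\subseteq\bR^D$ has $\dim_AA=D$, then for each $\ve>0$ there is a ball of $\bR^D$, of some radius $t$, all of whose points are within $\ve t$ of $A$.

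\begin{proof}[Proof of Theorem \ref{t:assouad}]
Suppose $\dim_AX<\alpha D$. If $\alpha\leq\frac12$, then $2\dim_NX\leq2\dim_AX<D$ by \cite{LR}. So Theorem \ref{t:embed} applies under either hypothesis.

Conversely, suppose $f:X^\alpha\to\bR^D$ is bi-Lipschitz and $\dim_AX\geq\alpha D$. Then $\dim_Af(X)=D$. By the fact above, for each $n$ there are $t>0$ and $x_0,\dots,x_n\in X$ with $|f(x_i)-f(x_{i+1})|\leq3t/n$ and $|f(x_0)-f(x_n)|\geq t$. The triangle inequality in $X$ gives $t^{1/\alpha}\leq Cn(t/n)^{1/\alpha}$, with $C$ independent of $n$. This is false for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cdim}]
Nagata dimension is a quasisymmetric invariant \cite{LS}. If $\operatorname{Cdim}X<D$, choose a quasisymmetric image $X'$ with $\dim_AX'<D$, and apply Theorem \ref{t:assouad} to $X'$ with $\alpha$ close to $1$.

Conversely, let $A\subseteq\bR^D$ be a quasisymmetric image of $X$, and suppose $\dim_AA=D$. Then rescaled copies of $A$ are arbitrarily dense in the unit ball. Thicken their covers from \eqref{e:nagata} by $cr/4$. This gives arbitrarily fine open covers of the unit ball with multiplicity at most $\dim_NX+1\leq D$, which is impossible. Hence $\operatorname{Cdim}X\leq\dim_AA<D$.

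For the group $G$, Buyalo and Lebedeva \cite{BL} showed that $\dim_N\partial G=k$. By Bonk and Schramm \cite{BS}, $G$ embeds quasi-isometrically into hyperbolic $(D+1)$-space exactly when $\partial G$ embeds quasisymmetrically into the $D$-sphere. As $k<D$, the image of such an embedding is a proper compact subset. So the sphere may be replaced by $\bR^D$, and the first part applies.
\end{proof}

\end{document}
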